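\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inv}{inv}
\newcommand{\id}{\mathrm{id}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Learning Mixtures of Many Mallows Models\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a distribution supported on $k$ rankings of $n$ items from samples corrupted by Kendall--Mallows noise with a known dispersion $\phi<1$. Without a separation assumption, existing algorithms run in polynomial time only for constant $k$. We give an algorithm that is polynomial in $n$, $k$ and the inverse accuracy for every fixed $\phi$. With $t=1/(1-\phi)$, it reaches $\ell_1$ error $\eps$ in time $(2k)^{O(\log 2t)}\poly(n/\eps)$, from a number of samples that is logarithmic in $n$. Nothing is assumed about the rankings or their weights. For $\phi\ge1/2$, the exponent of $k$ is optimal up to a constant factor. The method develops the idea, due to Jagabathula and Shah, of recovering a sparse function on permutations through unique witnesses. It also determines the order of the exponent in noisy population recovery on the hypercube with correlation $\mu$: we reduce it from $\tilde O(\mu^{-4})$ to the optimal $O(\log(2/\mu))$.
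\end{abstract}

\section{Introduction}

\IEEEPARstart{R}{anking} data rarely come from a population with a single opinion. In an election, voters fall into blocs, and each ballot is an imperfect copy of the order favored by a bloc. In a recommendation system, customers fall into types, and each customer departs somewhat from the preferences of his or her type. In both settings we would like to infer the underlying rankings and their frequencies from the individual ones.

The standard model for such data is a mixture of Mallows models~\cite{Mal}. One of $k$ central rankings is drawn at random. The observed ranking then has a probability that decays geometrically with the number of pairs on which it disagrees with the center. The centers may be so close that no observation can be attributed to its source. The question we address is whether the mixture can nevertheless be learned at a cost polynomial in $k$.

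Our starting point is the work of Jagabathula and Shah~\cite{JS}, who recover a sparse function on permutations from its exact marginals. They observe that a permutation can be separated from the rest of the support when it has a \emph{unique witness}, that is, a marginal event to which no other permutation in the support contributes. They show that random supports have such witnesses. Our supports are arbitrary and our data are noisy, so we use the idea in two modified forms. Every large set of rankings has a large subset with short unique witnesses, and this lets us find the centers. Also, a ranking can be separated from all nearby rankings by a short \emph{signed sum} of marginal events, and this lets us find the weights.

\subsection{Related Work}

Mallows mixtures with a common known dispersion are identifiable~\cite{Zag,CDKL}. The known algorithms that assume no separation are the following.
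\begin{itemize}
\item Awasthi, Blum, Sheffet and Vijayaraghavan~\cite{ABSV} learn two components in polynomial time.
\item Liu and Moitra~\cite{LM} handle any constant $k$. Their analysis rests on a lower bound of the form $n^{-4k}(kt)^{-O(k^2)}$ for the $\ell_1$ norm of a normalized signed combination of $k$ components. They allow different unknown dispersions, and show that in that generality parameter recovery needs a number of samples exponential in $k$.
\item Mao and Wu~\cite{MW} treat a common known dispersion, as we do. Their sample size is $\log n$ times a polynomial whose degree depends on $k$. For fixed $n$ and $k$ and equal weights, they show that the optimal sample size has order $t^{2\lfloor\log_2k\rfloor+2}$ as $t\to\infty$.
\item De, O'Donnell and Servedio~\cite{DOS} obtain time $n^{O(\log k)}$ for several noise distributions that are class functions. Kendall--Mallows noise is not one, and they leave its treatment open.
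\end{itemize}

The analogous problem for binary strings is \emph{noisy population recovery}~\cite{DRWY}, where each bit is flipped with probability $(1-\mu)/2$. For fixed $\mu$, Wigderson and Yehudayoff~\cite{WY} obtained time $\poly(k^{\log k},n,1/\eps)$, and Lovett and Zhang~\cite{LZ} obtained $\poly(k^{\log\log k},n,1/\eps)$. De, Saks and Tang~\cite{DST} reached $(k/\eps)^{\tilde O(\mu^{-4})}\poly(n)$, the best polynomial bound we know of.

We borrow several ideas from these papers. Growing a list of candidates one coordinate or item at a time appears in~\cite{DRWY,MW}. Lemma~\ref{lem:unique} is a version of the partial identification theorem of~\cite{WY}. Cancelling near points by a polynomial while suppressing far points by a test is the strategy of~\cite{LZ,DST}. Conditioning a Mallows ranking on blocks of positions is used in~\cite{LM}. Locating a sparse measure through a null vector of its moment matrix is classical~\cite{Pis}.

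\subsection{Our Contributions}

We settle the Kendall--Mallows case left open in~\cite{DOS}, with a polynomial rather than a quasi-polynomial bound. We also find the order of the exponent of $k$, both for this problem and for noisy population recovery. There are three new ingredients.

The first is a signed witness with at most $k\sum_{i\le\log_2k}\binom ri$ terms for $k$ points in a Hamming ball of radius $r$. The corresponding bound in~\cite{LZ} is of order $k^{O(1)}r^{\log_2k}$. We save a factorial, and this is decisive because the relevant radius is proportional to $\log k$.

The second is a way to combine witnesses with tests. On the hypercube this is done by inverting the noise on a few coordinates, which relies on independence. We use instead a Hilbert space inequality inside short windows of positions, and we let the tests see only a sparse random set of items.

The third is a rank test, based on unique witnesses, that never discards a candidate of significant weight. Because of it we need no lower bound on the weights.

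\subsection{Organization}

Section~\ref{sec:model} formulates the problem and Section~\ref{sec:main} states the results. The algorithm is given in Section~\ref{sec:algo}. Sections~\ref{sec:p1}--\ref{sec:p4} contain the proofs, and Section~\ref{sec:end} concludes.

\section{Problem Statement}\label{sec:model}

\subsection{Notations}

A ranking is a permutation $x\in S_n$, and $x(a)$ is the position of item $a\in[n]$. The Kendall distance $\dist(x,y)$ is the number of pairs of items that $x$ and $y$ order differently, and $\inv(w)=\dist(\id,w)$. A function is $k$-\emph{sparse} if it is nonzero on at most $k$ points. Norms and inner products use counting measure.

For $B\subseteq[n]$, the restriction $x_B$ is called a \emph{placement} of $B$. The marginal of a function $g$ on rankings is $g_B(z)=\sum_{x:x_B=z}g(x)$. A \emph{comparison} is a function $C(x)=\one[x(a)<x(b)]$ with $a\ne b$. Note that $1-C$ is also a comparison. A \emph{conjunction of width} $m$ is a product of $m\ge0$ comparisons. We write $Xg$ for the pointwise product of $X$ and $g$.

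\subsection{Noisy Observations}

Fix $\phi\in(0,1)$ and put $t=1/(1-\phi)$. The Mallows distribution with center $x$ is
\[
P_x(y)=\phi^{\dist(x,y)}/Z .
\]
It is the law of $w\circ x$ for $w\sim P_{\id}$. For $f:S_n\to\mathbb R$ let $Pf=\sum_xf(x)P_x$. If $f$ is a $k$-sparse probability distribution, then $Pf$ is a mixture of at most $k$ Mallows models.

We charge unit cost for arithmetic with $\phi$ and for drawing from an explicitly listed distribution. Then $P_x$ can be sampled in time $\poly(n)$, through the independent inversion counts described in the Appendix.

\subsection{Problem Formulation}

We are given $n$, $k$, $\phi$ and independent samples from $Pf$, where $f$ is an unknown $k$-sparse distribution. We want to approximate $f$ in $\ell_1$. Only conjunctions of width $O(\log k)$ will be cheap to estimate, and these need not supply unique witnesses.

\begin{example}
Let the support consist of $\id$ and $k-1$ disjoint adjacent transpositions. The $i$th transposition has a unique witness $C_i$ of width one. A conjunction that accepts only $\id$ needs width $k-1$. However, the signed sum $1-\sum_iC_i$ isolates $\id$, and its terms have width at most one.
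\end{example}

\emph{Question One.} How small can $\nm{Pf}/\nm f$ be for a $k$-sparse signed function $f$?

\emph{Question Two.} Can a $k$-sparse distribution be learned in time polynomial in both $n$ and $k$?

\emph{Question Three.} What do the answers imply for binary strings under bit flips?

\emph{Question Four.} How must the exponent of $k$ grow with the noise?

\section{Main Results}\label{sec:main}

All implied constants and polynomial degrees below are absolute.

\emph{Answer One.} The noise shrinks a sparse function by at most a polynomial factor, whatever the value of $n$. Define
\[
\sigma(k)=\lceil100t\rceil^{-100\lceil\log_22k\rceil}=(2k)^{-O(\log2t)} .
\]

\begin{theorem}\label{thm:stab}
Every $k$-sparse $f:S_n\to\mathbb R$ satisfies $\nm{Pf}\ge\sigma(k)\nm f$.
\end{theorem}

\emph{Answer Two.} The same dependence on $k$ is achieved by an algorithm.

\begin{theorem}\label{thm:alg}
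Let $f$ be a $k$-sparse distribution on $S_n$, and let $\eps,\delta\in(0,1/2)$. The witness-pruning algorithm of Section~\ref{sec:algo} uses
\[
(2k)^{O(\log2t)}\,\eps^{-8}\log(n/\delta)
\]
samples from $Pf$ and time $(2k)^{O(\log2t)}\poly(n,1/\eps,\log(1/\delta))$. With probability at least $1-\delta$, it returns a $k$-sparse distribution $\hat f$ with $\nm{\hat f-f}\le\eps$.
\end{theorem}

In particular, if all nonzero weights exceed $2\eps$, then $\{x:\hat f(x)>\eps\}$ is exactly the set of centers.

\emph{Answer Three.} For $\mu\in(0,1)$, let $T_\mu$ be the channel on $\{0,1\}^n$ that flips each bit independently with probability $(1-\mu)/2$.

\begin{theorem}\label{thm:bits}
Every $k$-sparse $f:\{0,1\}^n\to\mathbb R$ satisfies $\nm{T_\mu f}\ge(2k)^{-O(\log(2/\mu))}\nm f$. A $k$-sparse distribution $f$ can be learned from samples of $T_\mu f$ with the guarantees of Theorem~\ref{thm:alg}, where $t$ is replaced by $1/\mu$.
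\end{theorem}

\emph{Answer Four.} A familiar parity construction (cf.~\cite{MW}) gives the converse. We include it to make the comparison precise.

\begin{theorem}\label{thm:lower}
Let $k\ge2$, $m=\lfloor\log_2k\rfloor$, $n\ge2m$ and $\eps\in(0,1/2)$. Learning every $k$-sparse distribution to $\ell_1$ error $\eps$ with probability $2/3$ requires at least $(2t-1)^{2m}/(36\eps^2)$ samples under $P$, and at least $\mu^{-2m}/(36\eps^2)$ samples under $T_\mu$.
\end{theorem}

Thus the optimal exponent of $k$ is $\Theta(\log t)$ for $t\ge2$, and $\Theta(\log(1/\mu))$ for $\mu\le1/2$.

\section{Witness-Pruning Algorithm}\label{sec:algo}

\emph{Setup.} Put
\[
K=4k^2,\qquad \xi=\frac{\eps\,\sigma(K)^2}{32K},\qquad \eta=\frac{\xi}{3k(k+1)^2}.
\]
The algorithm uses estimates of $\ip fX$, accurate to within $\eta$, for conjunctions $X$ of width at most $4\log_2K$. Lemma~\ref{lem:est} will provide them. The conjunctions come from the next lemma.

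\begin{lemma}[Unique witnesses]\label{lem:unique}
Given a set $Y$ of $K$ orderings of $[j]$, one can find in time $\poly(K,j)$ a subset $U$ of size $k+1$ and conjunctions $X_u$ of width at most $2\log_2K$ such that $X_u(v)=\one[u=v]$ for $u,v\in U$.
\end{lemma}

\begin{proof}
For a conjunction $X$ of width $m$, let $\Phi(X)=(3/2)^m\,|\{v\in Y:X(v)=1\}|$. For each $u\in Y$ we maintain a conjunction $X_u$ with $X_u(u)=1$, initially the empty one.

Suppose that $u\ne v$, $X_u(v)=1$ and $\Phi(X_v)>\Phi(X_u)/2$. Choose a comparison $C$ with $C(u)=1$ and $C(v)=0$. Then
\[
\Phi(X_uC)+\Phi(X_u(1-C))=\tfrac32\Phi(X_u).
\]
If $\Phi(X_uC)<\Phi(X_u)$, replace $X_u$ by $X_uC$. Otherwise $\Phi(X_u(1-C))\le\Phi(X_u)/2<\Phi(X_v)$, and we replace $X_v$ by $X_u(1-C)$. Each step strictly lowers one potential. The potentials stay in $[1,K]$, so the widths stay at most $\log_{3/2}K\le2\log_2K$. Each potential has $O(K\log K)$ possible values, so the process stops after polynomially many steps.

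At the end, $X_u(v)=1$ with $u\neq v$ implies $\Phi(X_v)\le\Phi(X_u)/2$. Group the orderings by $\lfloor\log_2\Phi(X_u)\rfloor$. Within a group, $X_u(v)=\one[u=v]$. Some group has at least $K/(1+\log_2K)>k$ members.
\end{proof}

\emph{Description.} The first stage builds a list $\Lambda$ of candidates, and the second assigns weights to them.

\begin{enumerate}
\item Start with $\Lambda$ containing the single ordering of $\{1\}$. For $j=2,\dots,n$, replace $\Lambda$ by the set of all orderings obtained by inserting item $j$ into one of its members, and then repeat the following while $|\Lambda|>K$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:unique} to any $K$ members of $\Lambda$.
\item Form a symmetric estimate $\hat G$ of the matrix $G(u,v)=\ip f{X_uX_v}$, $u,v\in U$, with entrywise error at most $\eta$.
\item Find a unit vector $c$ that minimizes $c^{\sf T}\hat Gc$ to within $(k+1)\eta$. Delete from $\Lambda$ a $u\in U$ with largest $|c_u|$.
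\end{enumerate}
\item For $u\in\Lambda$ let $h_u(y)=P_u(y)/\sum_{v\in\Lambda}P_v(y)$. Using fresh samples and simulation, compute estimates $\hat b$ and $\hat\Gamma$, with entrywise error at most $\xi$, of
\[
b(u)=\ip{Pf}{h_u},\qquad \Gamma(u,v)=\ip{P_v}{h_u}.
\]
By linear programming, find a distribution $g$ on $\Lambda$ minimizing $\lVert\hat\Gamma g-\hat b\rVert_\infty$. Keep its $k$ largest entries, normalize, and output the result.
\end{enumerate}

\begin{lemma}\label{lem:prune}
If the estimates in the first stage have the stated accuracy, then $f$ has mass at most $\xi$ outside the final list.
\end{lemma}

\begin{proof}
Consider one deletion. We have $G=\sum_xf(x)\chi(x)\chi(x)^{\sf T}$ with $\chi(x)=(X_u(x))_{u\in U}$. So $G$ has order $k+1$ and rank at most $k$, and it has a null vector. The spectral norm of $\hat G-G$ is at most $(k+1)\eta$. Hence $c^{\sf T}Gc\le3(k+1)\eta$.

Let $u$ be the deleted ordering, and let $x$ be any ranking that induces $u$ on $[j]$. The unique witness property gives $\ip c{\chi(x)}=c_u$, and $c_u^2\ge1/(k+1)$. Since $f\ge0$,
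\[
f(x)\le(k+1)\,c^{\sf T}Gc\le\xi/k .
\]
Every ranking absent from the final list induces an ordering that was deleted at some step. At most $k$ such rankings have positive weight.
\end{proof}

\emph{Complexity of the algorithm.} There are at most $n^2K$ deletions, hence at most $n^2K(k+1)^2$ conjunctions to estimate. Apart from the estimation, the work is polynomial in $n$, $k$ and $1/\xi$.

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:p1}

We shall isolate the ranking at which $|f|$ is largest. A signed witness cancels the rankings near it, and a test on the noisy sample suppresses those far from it. Most of the work goes into showing that the two can be used together.

\subsection{Signed witnesses}

\begin{lemma}\label{lem:signed}
Let $\emptyset\ne Y\subseteq\{0,1\}^\ell$ and $V\subseteq[\ell]$. On $Y$, the function $\prod_{i\in V}(1-z_i)$ equals a sum of terms
\[
\pm\prod_{i\in S}z_i\prod_{i\in T}(1-z_i),\qquad S,T\subseteq V\text{ disjoint},\quad |S|+|T|\le\log_2|Y|,
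\]
in which the sets $S$ are distinct and each lies in the support of some member of $Y$.
\end{lemma}

\begin{proof}
We induct on $|V|$. For $V=\emptyset$ take the single term $1$.

Suppose some $i\in V$ has $z_i=1$ on more than half of $Y$. Let $Y'=\{z\in Y:z_i=0\}$. If $Y'$ is empty, take the empty sum. Otherwise multiply the expansion for $(Y',V\setminus\{i\})$ by $1-z_i$. Since $|Y'|\le|Y|/2$, the size bound holds.

In the remaining case, $Y_i=\{z\in Y:z_i=1\}$ has size at most $|Y|/2$ for every $i\in V$. Write
\[
\prod_{i\in V}(1-z_i)=1-\sum_{i\in V}z_i\prod_{j\in V,\,j<i}(1-z_j).
\]
Drop the summands with $Y_i=\emptyset$. In each other summand, replace the inner product by the expansion for $(Y_i,V\cap[i-1])$. This changes no value on $Y$ and respects the size bound. A set $S$ from the $i$th summand has largest element $i$ and lies in the support of a member of $Y_i$. The constant term has $S=\emptyset$. So the sets are distinct.
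\end{proof}

\subsection{Windows}

Partition the positions $[n]$ into intervals, called \emph{windows}. A \emph{face} is a maximal set of rankings that agree on which window contains each item. On a face $F$, consider the symmetric stochastic matrix
\[
\Pi(x,y)=\phi^{\dist(x,y)}/Z_F .
\]
Its row at $x$ is the law of $w\circ x$, where $w$ preserves each window and has probability proportional to $\phi^{\inv(w)}$. With a single window, $F=S_n$ and $\Pi=P$.

For any $x\in S_n$, let $x^F\in F$ be the ranking that orders the items within each window as $x$ does. Counting separately the pairs within a window and the pairs across windows gives $\dist(x,y)=\dist(x,x^F)+\dist(x^F,y)$ for $y\in F$. Therefore
\begin{equation}\label{eq:face}
P_x(y)=P_x(F)\,\Pi(x^F,y),\qquad y\in F .
\end{equation}
The following elementary estimates are proved in the Appendix.

\begin{lemma}\label{lem:aux}
Let $B$ be a set of $s$ items. For $x\in F$ and $y\sim\Pi(x,\cdot)$:
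\begin{enumerate}
\item[(a)] $\E\exp(\nm{y_B-x_B}/(4t))\le2^s$;
\item[(b)] $\sum_z\sqrt{\Pr(y_B=z)}\le(18t)^{s/2}$.
\end{enumerate}
If $u,v\in S_n$ satisfy $u(a)\ne v(a)$ for all $a\in B$, then:
\begin{enumerate}
\item[(c)] some event $E$ determined by $y_B$ has $P_u(E^c),\,P_v(E)\le2\exp(-s/(512t^4))$.
\end{enumerate}
\end{lemma}

The next lemma says that if noise makes $g$ small, then it also makes $Xg$ small, provided we observe only a few items.

\begin{lemma}\label{lem:local}
Let $g:F\to\mathbb R$, and let $X$ be a conjunction of width at most $m$ whose items lie in $B$. For every placement $z$ of $B$,
\begin{equation}\label{eq:point}
|(\Pi(Xg))_B(z)|\le t^{m/2}\,\nm g^{1/2}\,\nm{(\Pi g)_B}^{1/2}.
\end{equation}
If $g$ is $k$-sparse, then
\begin{equation}\label{eq:sum}
\nm{(\Pi(Xg))_B}\le t^{m/4}k^{1/2}(18t)^{|B|/2}\,\nm g^{3/4}\,\nm{\Pi g}^{1/4}.
\end{equation}
Finally, if $y\sim\Pi(x,\cdot)$, then
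\begin{equation}\label{eq:return}
\Pr(y_B=x_B)\ge(18t)^{-|B|}.
\end{equation}
\end{lemma}

\begin{proof}
Choose unit vectors $e_0,e_1\in\mathbb R^2$ with $\ip{e_0}{e_1}=\phi$, and put $v_x=\bigotimes_{a<b}e_{\one[x(a)<x(b)]}$. Then $\ip{v_x}{v_y}=\phi^{\dist(x,y)}$, so
\[
\ip h{\Pi h}=Z_F^{-1}\Big\lVert\sum_xh(x)v_x\Big\rVert_2^2
\]
for every $h$ on $F$. The linear map that fixes one of $e_0,e_1$ and kills the other has norm $(1-\phi^2)^{-1/2}\le t^{1/2}$. Applying one such map for each comparison in $X$, on the appropriate tensor factor, sends $v_x$ to $X(x)v_x$. Thus $\Pi$ is positive semidefinite and
\begin{equation}\label{eq:form}
\ip{Xh}{\Pi(Xh)}\le t^m\ip h{\Pi h}.
\end{equation}

The law of $y_B$ depends only on $x_B$, so $\Pi$ induces a stochastic matrix $\Pi^B$ on placements. All placements occurring in $F$ have equally many extensions in $F$. Restricting to functions that depend only on $x_B$ therefore shows that $\Pi^B$ is symmetric, is positive semidefinite, and satisfies \eqref{eq:form}. Also $(\Pi g)_B=\Pi^Bg_B$ and $(Xg)_B=Xg_B$. The Cauchy--Schwarz inequality for the form defined by $\Pi^B$ gives
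\[
|(\Pi^B(Xg_B))(z)|^2\le\Pi^B(z,z)\,t^m\ip{g_B}{\Pi^Bg_B}\le t^m\nm g\,\nm{(\Pi g)_B}.
\]
This is \eqref{eq:point}.

Let $\beta$ be the right side of \eqref{eq:point}. The left side is also at most $(\Pi|g|)_B(z)$, hence at most the geometric mean of these two bounds. By Lemma~\ref{lem:aux}(b), its sum over $z$ is at most
\[
\beta^{1/2}(18t)^{|B|/2}\sum_x|g(x)|^{1/2}\le\beta^{1/2}(18t)^{|B|/2}(k\nm g)^{1/2},
\]
which gives \eqref{eq:sum}.

For \eqref{eq:return}, let $\lambda$ be the row of $\Pi^B$ at $x_B$. The eigenvalues of $\Pi^B$ lie in $[0,1]$, so its diagonal dominates that of its square: $\lambda(x_B)\ge\sum_z\lambda(z)^2$. H\"older's inequality gives $\sum_z\lambda(z)^2\ge(\sum_z\sqrt{\lambda(z)})^{-2}$. Now apply Lemma~\ref{lem:aux}(b).
\end{proof}

\subsection{Observing a random set of items}

For the rest of this section, let $f$ be $k$-sparse with $\nm f=1$, and put
\[
\Delta=\nm{Pf},\qquad \tau=\lceil100t\rceil,\qquad d=\lceil\log_22k\rceil .
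\]
Let $I\subseteq[n]$ contain each item independently with probability $\tau^{-3}$. This set may be far too large for \eqref{eq:sum} to be useful. The point of the next proof is that only $O(d)$ of its items interact with a given conjunction.

\begin{lemma}\label{lem:post}
Let $X$ be a conjunction of width at most $d$ in which each item occurs at most twice. Then
\[
\E_I\nm{(P(Xf))_I}\le\tau^{15d}\Delta^{1/4}+2\tau^{-12d}.
\]
\end{lemma}

\begin{proof}
Write $X=C_1\cdots C_m$, and let $A$ be its set of items, so that $|A|\le2d$. For a placement $p$ of $A$ and $S\subseteq[m]$, define the conjunction
\[
X_{S,p}(x)=\prod_{e\in S}\one[C_e(x)\ne C_e(p)].
\]
We have $C_e(x)=C_e(p)\pm\one[C_e(x)\ne C_e(p)]$, with a sign depending only on $C_e(p)$. So for each $p$ we can expand $X=\sum_Sc_{S,p}X_{S,p}$ with $|c_{S,p}|\le1$. Taking $p=y_A$ gives
\begin{equation}\label{eq:pieces}
P(Xf)=\sum_{S,p}c_{S,p}\,\nu_{S,p},\qquad \nu_{S,p}(y)=\one[y_A=p]\,(P(X_{S,p}f))(y).
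\end{equation}

\emph{Discarding large displacements.} Put $L=\tau^2d$. Call $(S,p)$ \emph{good} if some $x\in\supp f$ has $X_{S,p}(x)=1$ and $\nm{p-x_A}\le L$. By Lemma~\ref{lem:aux}(a), the pieces that are not good have total norm at most
\begin{equation}\label{eq:bad}
2^d\max_xP_x(\nm{y_A-x_A}>L)\le8^de^{-L/(4t)}\le\tau^{-12d}.
\end{equation}
The number of integer vectors indexed by $A$ with $\ell_1$ norm at most $L$ is at most
\[
4^d\binom{L+2d}{2d}\le\big(e(\tau^2+2)\big)^{2d}\le\tau^{6d}.
\]
Hence there are at most $2^dk\tau^{6d}\le\tau^{7d}$ good pieces.

\emph{Choosing windows.} Fix a good $(S,p)$ and a ranking $x$ certifying it. If $\{a,b\}$ is the pair compared by some $C_e$ with $e\in S$, then $p$ and $x$ order it oppositely. Therefore
\[
|p(a)-p(b)|+1\le|p(a)-x(a)|+|p(b)-x(b)|.
\]
Each item occurs at most twice, so the intervals with endpoints $p(a),p(b)$ cover at most $2L$ positions in all. Merge intersecting intervals to form windows, and make every other position a singleton window. For a face $F$, let $Q_F$ be the set of items in the non-singleton windows. Then $|Q_F|\le2L$.

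Only faces containing some $y$ with $y_A=p$ contribute to $\nu_{S,p}$. In such a face, the two items of each pair in $S$ share a window. Thus $X_{S,p}(x)=X_{S,p}(x^F)$ for every $x\in S_n$. Define a $k$-sparse function on $F$ by
\[
g_F(x')=\sum_{x:\,x^F=x'}f(x)P_x(F).
\]
By \eqref{eq:face}, on $F$ we have
\[
Pf=\Pi g_F,\qquad \nu_{S,p}=\one[y_A=p]\,\Pi(X_{S,p}\,g_F).
\]
Moreover $\sum_F\nm{g_F}\le1$ and $\sum_F\nm{\Pi g_F}\le\Delta$.

\emph{Faces with $|Q_F\cap I|\le12d$.} Let $B=(A\cup I)\cap Q_F$. This set has at most $14d$ items and contains those of $X_{S,p}$. Items outside $Q_F$ have fixed positions on $F$, so there $y_B$ determines both $y_A$ and $y_I$. By \eqref{eq:sum},
\[
\nm{(\one_F\,\nu_{S,p})_I}\le\nm{(\Pi(X_{S,p}\,g_F))_B}\le\tau^{8d}\,\nm{g_F}^{3/4}\,\nm{\Pi g_F}^{1/4}.
\]
By H\"older's inequality, the sum over these faces is at most $\tau^{8d}\Delta^{1/4}$. The sum over all good pieces is then at most $\tau^{15d}\Delta^{1/4}$.

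\emph{The other faces.} The windows do not depend on $I$. So for each $F$,
\[
\Pr(|Q_F\cap I|>12d)\le\binom{2L}{12d}\tau^{-36d}\le\Big(\frac e{6\tau}\Big)^{12d}.
\]
In this event we use the trivial bound $\nm{\one_F\,\nu_{S,p}}\le(P|f|)(F\cap\{y_A=p\})$. For fixed $S$, summing the right side over $F$ and then over $p$ gives at most $1$. The expected contribution of these faces is thus at most $2^d(e/(6\tau))^{12d}\le\tau^{-12d}$. Together with \eqref{eq:pieces} and \eqref{eq:bad}, this proves the lemma.
\end{proof}

\subsection{Isolating the heaviest ranking}

Choose $u$ with $|f(u)|\ge1/k$, and put $r=\tau^8d$. For $v\in\supp f$ let $D_v=\{a:v(a)\ne u(a)\}$. Call $v$ \emph{near} if $|D_v|\le r$, and \emph{far} otherwise.

\emph{The witness.} For $1\le i<n$, let $z_i(x)$ indicate that $x$ reverses the two items at positions $i$ and $i+1$ of $u$. Each $z_i$ is a comparison, each item occurs in at most two of them, and $z(x)=0$ only for $x=u$. A pair reversed by $v$ contains an item of $D_v$, so $z(v)$ has at most $2r$ ones when $v$ is near.

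Apply Lemma~\ref{lem:signed} to $Y=\{z(v):v\text{ near}\}$ and $V=[n-1]$. We obtain a function $W$ with $W(u)=1$ and $W(v)=0$ for all other near $v$. It is a signed sum of at most
\[
k\sum_{i\le d}\binom{2r}i\le k\Big(\frac{2er}d\Big)^d\le\tau^{9d}
\]
conjunctions, each satisfying the hypothesis of Lemma~\ref{lem:post}. In particular $|W|\le\tau^{9d}$ everywhere.

\emph{The test.} For each far $v$, take the event of Lemma~\ref{lem:aux}(c) with $B=D_v\cap I$. Let $E_I$ be the intersection of these events; it is determined by $y_I$. Put $\psi(x)=\E_IP_x(E_I)$. With $\theta=1/(512t^4)\ge2\tau^{-4}$, every far $v$ satisfies
\[
\E_Ie^{-\theta|D_v\cap I|}=\big(1-\tau^{-3}(1-e^{-\theta})\big)^{|D_v|}\le e^{-\tau^{-3}\theta r/2}\le e^{-\tau d}.
\]
Hence $\psi(v)\le2e^{-\tau d}$ for far $v$, while $\psi(u)\ge1-2ke^{-\tau d}\ge1/2$.

\emph{Combining the two.} Since $2k\le2^d$ and $\tau\ge100$,
\[
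\Big|\sum_xf(x)W(x)\psi(x)\Big|\ge\frac1{2k}-2\tau^{9d}e^{-\tau d}\ge2^{-d-1}.
\]
On the other hand, each conjunction $X$ in $W$ satisfies
\[
\Big|\sum_xf(x)X(x)\psi(x)\Big|=\big|\E_I(P(Xf))(E_I)\big|\le\E_I\nm{(P(Xf))_I}.
\]
Lemma~\ref{lem:post} now gives $2^{-d-1}\le\tau^{24d}\Delta^{1/4}+2\tau^{-3d}$. It follows that $\tau^{24d}\Delta^{1/4}\ge2^{-d-2}\ge\tau^{-d}$, that is, $\Delta\ge\tau^{-100d}=\sigma(k)$. \qed

\section{Proof of Theorem~\ref{thm:alg}}\label{sec:p2}

\subsection{Estimating conjunctions}

\begin{lemma}\label{lem:est}
Let $f$ be a $k$-sparse distribution, $m\ge1$ and $\eta,\delta\in(0,1/2)$. Put $R=(18t)^{2m}$ and $\kappa=(\eta/9)^4/(t^mk^2R^2)$. From
\[
N=O\big(mkR\kappa^{-2}\log(kn/\delta)\big)
\]
samples of $Pf$, one can estimate $\ip fX$ to within $\eta$ for any $q$ adaptively chosen conjunctions of width at most $m$. The total failure probability is at most $\delta$, and each estimate takes time $\poly(N,n,\log q)$.
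\end{lemma}

\begin{proof}
Suppose a distribution $\lambda$ satisfies $\sum_z\sqrt{\lambda(z)}\le\sqrt{kR}$. Its empirical version from $N$ draws has expected $\ell_1$ error at most $\sum_z\sqrt{\lambda(z)/N}\le\sqrt{kR/N}$. If $N\ge4kR/\kappa^2$, the bounded differences inequality shows that the error exceeds $\kappa$ with probability at most $e^{-N\kappa^2/8}$. For $|B|\le2m$, Lemma~\ref{lem:aux}(b) shows that this applies to $(Pf)_B$ and to each $(P_x)_B$.

By \eqref{eq:return}, $f_B(z)\ge\kappa/k$ implies $(Pf)_B(z)\ge\kappa/(kR)$. Take a union bound over the at most $(n+1)^{2m}$ sets $B$ with $|B|\le 2m$. With probability at least $1-\delta/2$, two statements hold for all of them. The empirical version $\hat\lambda$ of $\lambda=(Pf)_B$ has error at most $\kappa$. The set $H$ of observed placements of $B$ contains every $z$ with $f_B(z)\ge\kappa/k$. This event does not depend on the queries.

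Given $X$, let $B$ be its set of items. Extend each $z\in H$ to a ranking $x_z$. By fresh simulation, compute an empirical version $\hat\lambda_z$ of $(P_{x_z})_B$ that has error at most $\kappa$ except with probability $\delta/(2qN)$. Use linear programming to find a distribution $\nu$ on $\{x_z:z\in H\}$ minimizing
\[
\Big\lVert\sum_{z\in H}\nu(x_z)\hat\lambda_z-\hat\lambda\Big\rVert_1 ,
\]
and return $\ip\nu X$.

For any feasible $\nu$, the objective is within $2\kappa$ of $\nm{(P(\nu-f))_B}$. Since $f_B$ has mass at most $\kappa$ outside $H$, some feasible point has objective at most $4\kappa$. Thus, for the optimal $\nu$, the function $g=\nu-f$ satisfies $\nm{(Pg)_B}\le6\kappa$ and $\nm g\le2$.

By \eqref{eq:point}, each entry of $(P(Xg))_B$ has absolute value at most $\beta=(12\kappa t^m)^{1/2}$. The entry at $z$ is also bounded by $(P\nu)_B(z)+\lambda(z)\le2\lambda(z)+|(Pg)_B(z)|$. These entries sum to $\ip gX$, so
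\[
|\ip gX|\le\sum_z\sqrt{2\beta\lambda(z)}+6\kappa\le\sqrt{2\beta kR}+6\kappa\le\eta .\qedhere
\]
\end{proof}

Apply the lemma with $m=\lceil4\log_2K\rceil$, $q=n^2K(k+1)^2$ and failure probability $\delta/2$. Both $R$ and $\eps/\eta$ are at most $(2k)^{O(\log2t)}$. So the first stage meets the sample and time bounds of the theorem, and the conclusion of Lemma~\ref{lem:prune} holds with probability at least $1-\delta/2$.

\subsection{Estimating the weights}

The functions $h_u$ take values in $[0,1]$. By Hoeffding's inequality, $O(\xi^{-2}\log(K/\delta))$ samples, and as many simulations per member of $\Lambda$, give $\hat b$ and $\hat\Gamma$ with failure probability at most $\delta/2$.

Form $f'$ by moving the mass of $f$ outside $\Lambda$ to one member of $\Lambda$. By Lemma~\ref{lem:prune}, $\nm{f'-f}\le2\xi$ and $\lVert\Gamma f'-b\rVert_\infty\le\xi$. Hence $f'$ has objective value at most $3\xi$ in the second stage. For the optimum $g$, the difference $c=g-f'$ therefore satisfies $\lVert\Gamma c\rVert_\infty\le6\xi$.

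Let $M=\sum_{v\in\Lambda}P_v$, which has total mass at most $K$. The function $c$ is $K$-sparse, so the Cauchy--Schwarz inequality and Theorem~\ref{thm:stab} give
\[
6\xi\nm c\ge c^{\sf T}\Gamma c=\sum_y\frac{(Pc)(y)^2}{M(y)}\ge\frac{\nm{Pc}^2}K\ge\frac{\sigma(K)^2\nm c^2}K .
\]
Thus $\nm{g-f}\le6K\xi/\sigma(K)^2+2\xi\le\eps/4$. Keeping the $k$ largest entries of $g$ removes no more than its mass outside $\supp f$, which is at most $\eps/4$. Normalizing changes the result by at most another $\eps/4$. The output is therefore within $\eps$ of $f$. \qed

\section{Proof of Theorem~\ref{thm:bits}: Bit Flips}\label{sec:p3}

We realize the bit flip channel inside a Mallows model. Let $\phi=(1-\mu)/(1+\mu)$, so that $t\le1/\mu$ and $\phi/(1+\phi)=(1-\mu)/2$. Split $2n$ items into the couples $\{2i-1,2i\}$. For $z\in\{0,1\}^n$, let $x_z$ be obtained from $\id$ by reversing the $i$th couple exactly when $z_i=1$. For $y\in S_{2n}$, let $b(y)\in\{0,1\}^n$ record which couples $y$ reverses. Then
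\[
\dist(x_z,y)=D(y)+\nm{z-b(y)},
\]
where $D(y)$ counts the inversions of $y$ between different couples. Exchanging the positions of the two items in a couple preserves $D$ and flips one bit of $b$. Consequently
\begin{equation}\label{eq:embed}
P_{x_z}(y)=T_\mu(z,b(y))\,\omega(y),
\end{equation}
where $\omega\propto\phi^D$ does not depend on $z$ and is a probability distribution on each fiber of $b$. To sample it on a given fiber, draw $y\sim P_{\id}$ and make the exchanges that bring $y$ into that fiber.

Put $\tilde f(x_z)=f(z)$, and $\tilde f=0$ elsewhere. By \eqref{eq:embed}, $\nm{P\tilde f}=\nm{T_\mu f}$, so Theorem~\ref{thm:stab} gives the inequality. If $f$ is a distribution, \eqref{eq:embed} also converts each sample of $T_\mu f$ into a sample of $P\tilde f$. Run the algorithm of Theorem~\ref{thm:alg} and push its output forward by $b$. This increases neither the sparsity nor the $\ell_1$ error. \qed

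\section{Proof of Theorem~\ref{thm:lower}: Limitation on Learning}\label{sec:p4}

On $\{0,1\}^m$, let $\chi(z)=(-1)^{z_1+\dots+z_m}$ and $f_\pm=2^{-m}(1\pm2\eps\chi)$. These distributions are $k$-sparse and $\nm{f_+-f_-}=4\eps$, so a learner must distinguish them. Their noisy versions are $2^{-m}(1\pm\theta\chi)$ with $\theta=2\eps\mu^m$, and have Hellinger affinity $\sqrt{1-\theta^2}$. With $N$ samples, the squared total variation distance is therefore at most $1-(1-\theta^2)^N\le N\theta^2$. Success probability $2/3$ requires distance at least $1/3$. Hence $N\ge\mu^{-2m}/(36\eps^2)$. Padding with zeros gives the claim on $\{0,1\}^n$.

For rankings, use $m$ couples and keep the other $n-2m$ items fixed in all centers. The factorization \eqref{eq:embed} still holds, so a sample carries no information about $z$ beyond $b(y)$. The same bound follows with $1/\mu=(1+\phi)/(1-\phi)=2t-1$. \qed

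\section{Conclusion}\label{sec:end}

We showed that a mixture of $k$ Mallows models with a fixed, common and known dispersion can be learned in time polynomial in $n$ and $k$, for arbitrary centers and weights. Unique witnesses produce a short list of candidate centers, and signed witnesses show that their weights are stably determined. The exponent of $k$ grows logarithmically with the noise scale, both here and in noisy population recovery, and this growth is necessary.

We did not determine the constant in the exponent. The dependence on the accuracy is $\eps^{-8}$ in our upper bound and $\eps^{-2}$ in the lower bound. When the dispersions are different and unknown, the lower bound of~\cite{LM} excludes parameter recovery at a cost polynomial in $k$, and we have not addressed density estimation in that setting.

\appendix[Proof of Lemma~\ref{lem:aux}]

Write $y=w\circ x$, and define the inversion counts
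\[
J_i^+=|\{j>i:w(j)<w(i)\}|,\qquad J_i^-=|\{j<i:w(j)>w(i)\}|.
\]
Then $w(i)=i+J_i^+-J_i^-$. The vector $(J_i^+)_i$ is the classical Lehmer code. It maps the window-preserving permutations bijectively onto a product of sets $\{0,\dots,n_i\}$, and its entries sum to $\inv(w)$. So the $J_i^+$ are independent, with $\Pr(J_i^+=j)\propto\phi^j$ on $\{0,\dots,n_i\}$. By reflection, the same is true of the family $(J_i^-)_i$. We do not use independence between the two families.

Each such variable $J$ satisfies $\Pr(J>\rho)\le\phi^\rho\le e^{-\rho/t}$ for all real $\rho\ge0$. Hence $\E e^{J/(2t)}\le2$ and $\E J^j\le j!\,t^j$.

(a) We have $|w(i)-i|\le J_i^++J_i^-$. Sum over $i\in x(B)$, apply the Cauchy--Schwarz inequality to the two families, and use independence within each. This gives the bound $(2^s\cdot2^s)^{1/2}$.

(b) By the Cauchy--Schwarz inequality and (a),
\[
\Big(\sum_z\sqrt{\Pr(y_B=z)}\Big)^2\le2^s\Big(\sum_{j\in\mathbb Z}e^{-|j|/(4t)}\Big)^s\le2^s(1+8t)^s\le(18t)^s .
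\]

(c) We may assume $s\ge1$. Here $w\sim P_{\id}$. Pair each $w$ having $w(i)<w(i+1)$ with the permutation obtained by exchanging these two values, which is $\phi$ times as likely. This shows that
\[
\E w(i+1)-\E w(i)\ge\frac{1-\phi}{1+\phi}\ge\frac1{2t}.
\]
Let $\Sigma(y)=\sum_{a\in B}\operatorname{sign}(v(a)-u(a))\,y(a)$. Its mean under $P_v$ exceeds its mean under $P_u$ by at least $s/(2t)$. Let $E$ be the event that $\Sigma$ is at most the midpoint of the two means.

Either error requires $\Sigma$ to deviate from its mean by at least $s/(4t)$ in a specified direction. One of two signed sums, each of $s$ independent centered variables $J-\E J$, must then be at least $s/(8t)$. For $|\alpha|\le1/(2t)$, the moment bounds give $\E e^{\alpha J}\le1+\alpha\E J+2\alpha^2t^2$, and so $\E e^{\alpha(J-\E J)}\le e^{2\alpha^2t^2}$. With $\alpha=1/(32t^3)$, Markov's inequality bounds each of the two probabilities by
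\[
\exp\Big(-\frac{\alpha s}{8t}+2\alpha^2t^2s\Big)=\exp\Big(-\frac s{512t^4}\Big).
\]
Adding them proves (c). \qed

\end{document}
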